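\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}
\title{Extreme value limits and bootstrap confidence bands\\ for the log-concave maximum likelihood estimator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\e{\varepsilon}
\def\eop{\hfill\mbox{$\Box$}\medskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\maketitle

\noindent ABSTRACT. We derive the limit distribution of the supremum distance, on a compact interval, between a log-concave density and its maximum likelihood estimator. After normalization, the largest overestimate and the largest underestimate converge to independent Gumbel variables. Both are of order $(n^{-1}\log n)^{2/5}$, with explicit constants, and the first exceeds the second by the factor $2^{3/5}$. Resampling from a smoothed version of the estimator gives simultaneous confidence bands whose coverage error is a negative power of $n$. The same extreme value limit is obtained for the least squares estimators of a convex regression function and of a convex density.

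\section{Introduction}
\label{intro}
The theory of confidence bands for densities starts with Bickel and Rosenblatt (1973), who showed that the maximal standardized error of a kernel estimator has a Gumbel limit. Estimators defined by a shape constraint are not linear in the data, and the corresponding theory came much later. For the Grenander estimator and related estimators of monotone functions it was obtained by Durot, Kulikov and Lopuha\"a (2012). Their proof passes to the inverse of the estimator, which is the location of the maximum of an explicit process.

Under a convexity constraint no such representation is available. The best known estimator of this kind is the maximum likelihood estimator (MLE) $\hat f_n$ of a log-concave density $f$. D\"umbgen and Rufibach (2009) proved that its supremum error on a compact interval is $O_p((n^{-1}\log n)^{2/5})$ if $\log f$ has a Lipschitz derivative, and D\"umbgen, Freitag and Jongbloed (2004) obtained this rate in concave regression. Limit distributions at a fixed point were found by Groeneboom, Jongbloed and Wellner (2001a,b) for convex functions and by Balabdaoui, Rufibach and Wellner (2009) for the log-concave MLE. They lead to pointwise confidence intervals, see Azadbakhsh, Jankowski and Gao (2014) and Deng, Han and Sen (2023). The simultaneous bands of D\"umbgen (2003) and of Walther, Ali, Shen and Boyd (2022) are built from multiscale tests instead of the estimator, and guarantee a lower bound on the coverage. To our knowledge, neither a limit distribution nor an exact constant has been found for the supremum error of any of these estimators.

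We solve this problem here. In work on two-sample tests with current status data, Groeneboom (2012) views an unsmoothed MLE as a histogram with many cells, the model entering only through the expected number of cells. He also shows, for a smoothed likelihood ratio statistic, that an unknown centering need not be computed: resampling from a smooth estimate, with a bandwidth large enough to estimate the relevant derivative, reproduces it. The first idea is a heuristic in that paper. We prove a similar property for the log-concave MLE, by coupling the whole error process to one stationary process, observed over a time proportional to the effective number of cells. The second idea then gives confidence bands, although the centering in our extreme value limit has no known closed form. Smoothed resampling was used earlier for the Grenander estimator at a point by Kosorok (2008) and Sen, Banerjee and Woodroofe (2010).

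We first recall the two characterizations on which everything rests. Let $X_1,\dots,X_n$ be a sample from $f=e^{-V}$, where $V$ is convex, and let $F$ and $\F_n$ be the true and the empirical distribution function. The MLE is $\hat f_n=e^{-\hat V_n}$, where $\hat V_n$ is convex and piecewise linear on the range of the data. If $\hat F_n$ is its distribution function, Theorem 2.4 of D\"umbgen and Rufibach (2009) gives
\begin{equation}
\label{char}
G_n(x)=\int_{-\infty}^x\bigl\{\F_n(y)-\hat F_n(y)\bigr\}\,dy\ge0,\quad\mbox{with equality at the kinks of }\hat V_n.
\end{equation}

Next, let $W$ be standard two-sided Brownian motion and $Y(t)=\int_0^tW(s)\,ds+t^4/24$. By Theorem 2.1 of Groeneboom, Jongbloed and Wellner (2001a) and Brownian scaling, there is an almost surely unique function $H\ge Y$, the ``invelope'', such that $H''$ is convex and $\int(H-Y)\,dH'''=0$. Put
$$
Z(t)=H''(t)-\tfrac12t^2,\qquad G=H-Y.
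$$
In terms of this pair the conditions read
\begin{equation}
\label{canon}
dG'=Z\,dt-dW,\qquad \mu=dZ'+dt\ge0,\qquad G\ge0,\qquad G=0\mbox{ on the support of }\mu.
\end{equation}
They are invariant under time shifts, so uniqueness implies that $Z$ is stationary. We call the points of the support of $\mu$ knots, and the components of its complement gaps. Since $G$ is nonnegative and continuously differentiable, $G=G'=0$ at each knot. On a gap we have $Z''=-1$.

\section{The supremum distance for the log-concave MLE}
\label{section:sup}
Fix an interval $[a,b]$, $a<b$, in the interior of a compact interval $J$, and numbers $\beta\in(0,1]$ and $A\ge1$. Let ${\cal F}={\cal F}(J,\beta,A)$ be the class of log-concave densities $f=e^{-V}$ for which $\kappa=V''$ exists on $J$ and
$$
|V(x)|\le A,\qquad A^{-1}\le\kappa(x)\le A,\qquad|\kappa(x)-\kappa(y)|\le A|x-y|^\beta,\qquad x,y\in J.
$$
Outside $J$ only log-concavity is assumed. Define
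\begin{equation}
\label{lambda}
\lambda=(f^3\kappa)^{1/5},\qquad\nu=(f\kappa^2)^{1/5},\qquad\tau=\int_a^b\nu(x)\,dx,
\end{equation}
and
$$
D_n(x)=n^{2/5}\,\frac{f(x)-\hat f_n(x)}{\lambda(x)}\,,\qquad M_n^\pm=\sup_{x\in[a,b]}\pm D_n(x).
$$
Thus $M_n^+$ is the largest standardized underestimate and $M_n^-$ the largest overestimate. The first result shows that their joint distribution depends on $f$ essentially only through $\tau n^{1/5}$, the effective number of cells.

\begin{theorem}
\label{th:coupling}
There are constants $C,\delta>0$, depending only on $[a,b]$ and ${\cal F}$, with the following property. For each $f\in{\cal F}$ and $n\ge2$, the sample and the process $Z$ can be defined on one probability space in such a way that, with probability at least $1-Cn^{-\delta}$,
$$
\sup_{x\in[a,b]}\left|D_n(x)-Z\left(n^{1/5}\int_a^x\nu(y)\,dy\right)\right|\le Cn^{-\delta}
\quad\mbox{and}\quad\sup_{x\in[a,b]}|D_n(x)|\le C\log^2n.
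$$
\end{theorem}

Let $u_n^\pm$ be the $e^{-1}$-quantile of $\sup\{\pm Z(t):0\le t\le n^{1/5}\}$. These two sequences are universal: they depend neither on $f$ nor on the interval. Our main result is the following.

\begin{theorem}
\label{th:gumbel}
Let $f\in{\cal F}$. Then, for all $x_+,x_-\in\R$, as $n\to\infty$,
\begin{equation}
\label{gumbel}
\P\left\{\frac{\log n}2\left(\frac{M_n^+}{u_n^+}-1\right)\le x_+,\ \frac{\log n}2\left(\frac{M_n^-}{u_n^-}-1\right)\le x_-\right\}
\longrightarrow\exp\left\{-\tau\left(e^{-x_+}+e^{-x_-}\right)\right\}.
\end{equation}
Moreover,
\begin{equation}
\label{centering}
\begin{split}
u_n^-&=\left(\tfrac34\log n\right)^{2/5}+O\left((\log n)^{-1/25}\right),\\
u_n^+&=2^{-3/5}\left(\tfrac34\log n\right)^{2/5}+O\left((\log n)^{-1/25}\right).
\end{split}
\end{equation}
\end{theorem}

\begin{remark}
{\rm It follows that $\sup_{[a,b]}|D_n|=M_n^-$ with probability tending to one. So the two-sided supremum has the same Gumbel limit as $M_n^-$, and its difference with $(\frac34\log n)^{2/5}$ tends to zero in probability. Applying the theorem also to a short subinterval on which $\lambda$ is close to its maximum, we get
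$$
\left(\frac n{\log n}\right)^{2/5}\sup_{[a,b]}|\hat f_n-f|\stackrel p\longrightarrow\left(\tfrac34\right)^{2/5}\max_{[a,b]}\,(f^3\kappa)^{1/5}.
$$
In particular, the logarithm in the bound of D\"umbgen and Rufibach (2009) cannot be removed.}
\end{remark}

\begin{remark}
{\rm The fluctuations in (\ref{gumbel}) are of order $(\log n)^{-3/5}$. So (\ref{centering}) does not allow us to replace $u_n^\pm$ by their leading terms in (\ref{gumbel}). The method of section \ref{section:bootstrap} makes their computation unnecessary.}
\end{remark}

\section{The tails of the limit process}
\label{section:tails}
To pass from Theorem \ref{th:coupling} to Theorem \ref{th:gumbel} we need the tail behavior of
$$
M^\pm(L)=\sup_{t\in[0,L]}\pm Z(t),\qquad q_\pm(u,L)=\P\{M^\pm(L)>u\}.
$$
Among the functions $z$ with $z''\ge-1$ and $\pm z(0)\ge u$, the smallest $L_2$-norm $\|z\|$ is attained by
\begin{equation}
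\label{profiles}
z_u^+(t)=\left(u-\tfrac12t^2\right)_+,\qquad z_u^-(t)=-\tfrac12\left(|t|-\sqrt u\right)\left(|t|-2\sqrt u\right)1_{\{|t|\le2\sqrt u\}},
\end{equation}
see (\ref{varineq}) below. Up to scaling, these are the kernels used by D\"umbgen (2003) in his optimal bands for convex functions. For $I_\pm(u)=\frac12\|z_u^\pm\|^2$, integration gives
\begin{equation}
\label{rates}
I_+(u)=\frac{8\sqrt2}{15}\,u^{5/2},\qquad I_-(u)=\frac4{15}\,u^{5/2},\qquad\int z_u^\pm(t)\,dt=\pm I_\pm'(u).
\end{equation}
We write $W(U)$ for the increment of $W$ over an interval $U$, and $|U|$ for the length of $U$.

\begin{theorem}
\label{th:tails}
Let $u\to\infty$, and let $L\ge0$ vary with $u$ in such a way that $L=O(u)$. Then:
\begin{enumerate}
\item[(i)] For some constant $C$ and all large $u$,
$$
-I_\pm(u)-Cu^{7/5}\le\log q_\pm(u,L)\le-I_\pm(u)+C\log u.
$$
\item[(ii)] If the interval $U$ contains $[-2\sqrt u,L+2\sqrt u]$ and $|U|=O(u)$, then
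$$
\P\left\{\left|W(U)\mp I_\pm'(u)\right|\ge u^{5/4}\bigm|M^\pm(L)>u\right\}\longrightarrow0.
$$
\item[(iii)] If $x_u\to x\in\R$, then $q_\pm\bigl(u+x_u/I_\pm'(u),L\bigr)\big/q_\pm(u,L)\to e^{-x}$.
\end{enumerate}
\end{theorem}

Part (iii) is what the Gumbel limit requires, and it is much finer than part (i). It is obtained without evaluating $q_\pm$. Adding a small constant drift to $W$ on a long interval $U$ adds the same constant to $Z$ in the middle of $U$, up to a negligible error. The likelihood ratio of this change depends only on $W(U)$, and by (ii) this variable is nearly deterministic when $Z$ has a high excursion.

\begin{remark}
{\rm For $L=0$ the theorem describes the pointwise limit distribution of convexity constrained estimators. This distribution is not symmetric, contrary to a side remark in section 2 of Balabdaoui, Rufibach and Wellner (2009), on which their theorems do not depend. A convex fit can make a sharp dip but not a sharp peak.}
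\end{remark}

\section{A bootstrap method for constructing confidence bands}
\label{section:bootstrap}
Let $K(x)=\frac{35}{32}(1-x^2)_+^3$ be the triweight kernel, and define
$$
\tilde f_n(x)=\int\frac1{b_n}K\left(\frac{x-y}{b_n}\right)\hat f_n(y)\,dy,\qquad b_n\asymp n^{-\gamma},\quad0<\gamma<1/5.
$$
As a convolution of log-concave densities, $\tilde f_n$ is log-concave. Smoothing the log-concave MLE by convolution was proposed by D\"umbgen and Rufibach (2009), see also Chen and Samworth (2013). They choose the bandwidth to match the sample variance, whereas we need it to be large enough for estimating $\kappa$.

Let $\tilde\lambda_n$ and $\tilde\tau_n$ be given by (\ref{lambda}), with $\tilde f_n$ in place of $f$, and fix a weight $\rho>0$. Draw a sample of size $n$ from $\tilde f_n$, compute its unsmoothed log-concave MLE $\hat f_n^*$, and put
$$
M_n^*=n^{2/5}\sup_{[a,b]}\frac{\max\bigl\{\hat f_n^*-\tilde f_n,\ \rho(\tilde f_n-\hat f_n^*)\bigr\}}{\tilde\lambda_n}\,.
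$$
For $\alpha\in(0,1)$, let $c_n^*$ be the $(1-\alpha)$-quantile of the conditional distribution of $M_n^*$, given the data. If $\tilde\lambda_n$ is not defined and positive on all of $[a,b]$, the band below may be chosen arbitrarily.

\begin{theorem}
\label{th:bootstrap}
There is a $\delta>0$ such that, uniformly in $f\in{\cal F}$,
$$
\P\left\{\hat f_n-\frac{c_n^*\tilde\lambda_n}{n^{2/5}}\le f\le\hat f_n+\frac{c_n^*\tilde\lambda_n}{\rho\,n^{2/5}}\ \mbox{ on }[a,b]\right\}=1-\alpha+O\left(n^{-\delta}\right).
$$
Moreover, $c_n^*/(\frac34\log n)^{2/5}\to\max\{1,2^{-3/5}\rho\}$ in probability.
\end{theorem}

The choice $\rho=1$ gives a symmetric band. The choice $\rho=2^{3/5}$ has the same limiting coverage, and its width is asymptotically smaller by the factor $(1+2^{-3/5})/2\approx0.83$.

The proof of the coverage statement compares both the original and the bootstrap statistic with a supremum of $Z$, and does not go through the Gumbel limit. For kernel estimators, the advantage of the bootstrap over the extreme value approximation was shown by Hall (1991). Combining a coupling with an anti-concentration bound is the approach of Chernozhukov, Chetverikov and Kato (2014). Their bound is for Gaussian processes, so we prove one for $Z$ in Lemma \ref{lem:anti}.

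\section{Other convexity constrained estimators}
\label{section:other}
The coupling uses only a characterization like (\ref{char}), consistency and a Brownian approximation of the data. We therefore also get the limit for the two least squares estimators of Groeneboom, Jongbloed and Wellner (2001b). In both models $V$ now denotes the convex function to be estimated.
\begin{enumerate}
\item[(a)] We observe $Y_i=V(i/n)+\e_i$, $1\le i\le n$, where $V$ is convex and continuous on $[0,1]$, and the $\e_i$ are i.i.d.\ and sub-Gaussian, with mean zero and variance $\sigma^2>0$. The estimator $\hat V_n$ minimizes the sum of squares over convex functions, and is linear between design points.
\item[(b)] We observe a sample from a bounded, convex, decreasing density $V$ on $[0,\infty)$. The estimator $\hat V_n$ minimizes $\frac12\int g^2\,dx-\int g\,d\F_n$ over convex integrable functions $g$. Here we put $\sigma^2=V$.
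\end{enumerate}

\begin{theorem}
\label{th:other}
In model (a) or (b), let $\kappa=V''$ be positive and H\"older continuous on a compact interval $J$ in the interior of the domain, which has $[a,b]$ in its interior, and let $\sigma>0$ on $J$. Then (\ref{gumbel}) holds, with the same $u_n^\pm$, for
$$
M_n^\pm=n^{2/5}\sup_{[a,b]}\frac{\pm(\hat V_n-V)}{(\sigma^4\kappa)^{1/5}}\,,\qquad\tau=\int_a^b(\kappa/\sigma)^{2/5}\,dx.
$$
\end{theorem}

\section{Concluding remarks}
\label{section:conclusion}
We have obtained the analogue of the Bickel--Rosenblatt theorem for three convexity constrained estimators, and asymptotically exact bands around the log-concave MLE. The second derivative only has to be positive and H\"older continuous of some order, which need not be known. Smoothing is used for the width of the band, but not for the estimator itself.

The theorems do not cover points where the curvature vanishes, or the ends of the support. Unlike the bands of Walther et al.\ (2022), ours carry no finite sample guarantee over all log-concave densities, and we have not studied them by simulation. The exponents $\delta$ and $7/5$ have not been optimized. An expansion of $\log q_\pm$ up to $o(1)$, which would make the centering in (\ref{gumbel}) fully explicit, is not given here.

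\section{Appendix}
\label{section:appendix}
Throughout, $c$ and $C$ are positive constants which may change from line to line.

We call a pair $(z,g)$ of continuous functions {\it $\ell$-regular} on an interval $Q$, with curvature $k$, if $k$ is a function with values in $[0,2]$ and the following two conditions hold on $Q$.
\begin{enumerate}
\item[(R1)] The distribution $z''+k$ is a nonnegative measure, $g\ge0$, and $g=0$ on the support of this measure.
\item[(R2)] Each closed subinterval of length $\ell$ contains a zero of $g$, and also a point where $|z|\le\ell^2$.
\end{enumerate}
For such a pair we have, at all points at distance at least $3\ell$ from the ends of $Q$,
\begin{equation}
\label{apriori}
|z|\le C\ell^2,\qquad|z'|\le C\ell,
\end{equation}
where $z'$ is either one-sided derivative and $C$ is absolute. To see this, pass to $z(\ell t)/\ell^2$ and $g(\ell t)/\ell^4$, so that $\ell=1$, and let the point be $0$. By (R2) the convex function $z(t)+t^2$ is at most $10$ somewhere in $[-3,-2]$ and somewhere in $[2,3]$, hence on $[-2,2]$. It is at least $-1$ somewhere in $[-\frac12,\frac12]$. So it is bounded on $[-2,2]$ and Lipschitz on $[-1,1]$, with absolute constants.

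The first lemma replaces the inverse process of the monotone theory. It is an exponentially weighted energy estimate, of a type familiar for elliptic equations (Agmon 1982).

\begin{lemma}
\label{lem:stability}
Let $R\ge10\ell$ and $0\le\e\le1$. Let $(z_1,g_1)$ and $(z_2,g_2)$ be $\ell$-regular on $[-R,R]$, with curvatures satisfying $|k_1-k_2|\le\e$. Suppose that
$$
(g_1-g_2-r)''=z_1-z_2
$$
for a continuous function $r$ with $|r|\le\e\ell^4$. Then, with absolute constants,
$$
|z_1(0)-z_2(0)|\le C\ell^2\left(\e^{1/3}+e^{-cR/\ell}\right).
$$
\end{lemma}

\noindent{\bf Proof.} By scaling we may take $\ell=1$. We work on $(-R',R')$, where $R'$ is the largest multiple of $3$ not exceeding $R-3$. Put $y=z_1-z_2$, $D=g_1-g_2-r$ and $\mu_i=z_i''+k_i$. By (\ref{apriori}), $y$, $y'$ and the $\mu_i$-measures of unit intervals are bounded by $C$.

The function $g_1-g_2$ is nonpositive at zeros of $g_1$ and nonnegative at zeros of $g_2$. So each unit interval contains a point where $|D|\le\e$. Take such points in the first and last third of an interval $Q$ of length $3$. Between them there is a point with $|D'|\le2\e$. Since $D''=y$, it follows that
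\begin{equation}
\label{poincare}
\sup_Q\left(D^2+D'^2\right)\le C\left(\int_Qy^2\,dt+\e^2\right).
\end{equation}
In particular, $D$ and $D'$ are bounded.

Let $\chi(t)=1/\cosh(\theta t)$, where $0<\theta\le1$. Then $|\chi'|\le\theta\chi$, $|\chi''|\le\theta\chi$ and $\int\chi\,dt\le\pi/\theta$. Integration by parts gives, for $X=\int\chi y^2\,dt=\int\chi yD''\,dt$,
$$
X=\int\chi D\,dy'-\int(\chi''D+2\chi'D')y\,dt+\Bigl[\chi yD'-\chi y'D+\chi'yD\Bigr]_{-R'}^{R'}.
$$
The boundary term is at most $Ce^{-\theta R'}$. By (R1),
$$
(g_1-g_2)\,d(\mu_1-\mu_2)=-g_1\,d\mu_2-g_2\,d\mu_1\le0.
$$
Hence $D\,dy'\le\e\,d(\mu_1+\mu_2)+\e|D|\,dt$, and the first integral is at most $C\e/\theta$. On an interval of length $3$ the weight $\chi$ varies by a factor at most $e^3$. So by (\ref{poincare}) the second integral is bounded in absolute value by
$$
C\theta\int\chi\left(D^2+D'^2+y^2\right)dt\le C_1\theta X+C\e^2,
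$$
where $C_1\ge1$ does not depend on $\theta$. Taking $\theta=1/(2C_1)$ we get $X\le C(\e+e^{-\theta R'})$. Finally $|y(0)|^3\le CX$, because $y$ is bounded and Lipschitz.\eop

For a bounded interval $U$ and $\eta\in\R$, let $W^\eta(t)=W(t)+\eta\int_0^t1_U(s)\,ds$. The Cameron--Martin formula says that
\begin{equation}
\label{CM}
E\,\Phi(W)=E\left[\Phi(W^\eta)\exp\left\{-\eta W(U)-\tfrac12\eta^2|U|\right\}\right]
\end{equation}
for measurable $\Phi\ge0$. In particular the solution $(Z^\eta,G^\eta)$ of (\ref{canon}) for $W^\eta$ is defined almost surely. In the next lemma $Q^R$ is the closed $R$-neighborhood of $Q$.

\begin{lemma}
\label{lem:local}
There are absolute constants $\ell_0,c,C$ such that the following holds for $\ell\ge\ell_0$, $R\ge10\ell$ and intervals $Q,Q_1,\dots,Q_m$ of length at most $L$, with
$$
\Delta=C\ell^2e^{-cR/\ell},\qquad p=C(L+R)e^{-c\ell^5}.
$$
\begin{enumerate}
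\item[(i)] With probability at least $1-p$, the pair $(Z,G)$ is $\ell$-regular on $Q^R$ and all gaps meeting $Q^R$ are shorter than $\ell/3$.
\item[(ii)] If $U\supset Q^R$ and $|\eta|\le1$, then $\sup_Q|Z^\eta-Z-\eta|\le\Delta$ with probability at least $1-p$.
\item[(iii)] If the $Q_j$ have mutual distances at least $2R$, there are independent copies $Z_1,\dots,Z_m$ of $Z$ such that $\max_j\sup_{Q_j}|Z-Z_j|\le\Delta$ with probability at least $1-mp$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} Let $c_0=10^{-5}$, and consider the event
\begin{equation}
\label{omega}
|W(t+s)-W(t)|\le c_0\max\{\ell,|s|\}^3,\qquad t\in Q^R,\ s\in\R.
\end{equation}
The oscillation of $W$ on an interval of length $3\cdot2^j\ell$ exceeds $c_0(2^{j-1}\ell)^3$ with probability at most $C\exp\{-c(2^j\ell)^5\}$. Covering $Q^R$ by intervals of length $\ell$ and summing over $j\ge0$, we find that (\ref{omega}) fails with probability at most $p/2$.

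Suppose that (\ref{omega}) holds, even with $2c_0$ in place of $c_0$. There is no unbounded gap, since on it the term $-t^4/24$ in $G$ would dominate and make $G$ negative. Consider a gap meeting $Q^R$, with length $d$ and midpoint $t_0$, and put $\psi(t)=|t-t_0|-d/4$. On the gap $\psi$ is orthogonal to linear functions, and $G=G'=0$ at the ends. Integrating over the gap, we get
$$
0\le2G(t_0)=\int\psi\,dG'=-\frac{d^4}{192}-\int\psi\,dW\le-\frac{d^4}{192}+4c_0\,d\max\{\ell,d\}^3.
$$
This forces $d<\ell/3$. So each subinterval of $Q^R$ of length $\ell$ contains two knots at distance at least $\ell/3$. The integral of $Z$ between them equals the increment of $W$, and hence $|Z|\le6c_0\ell^2$ at some point between them. This proves (i).

For large $\ell_0$, (\ref{omega}) implies the same bound with $2c_0$ for $W^\eta$. Then $(Z^\eta,G^\eta)$ and $(Z+\eta,G)$ are both $\ell$-regular on $Q^R$, and $(G^\eta-G)''=Z^\eta-Z-\eta$ there. Lemma \ref{lem:stability} with $\e=0$, centered at each point of $Q$, gives (ii).

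For (iii), let $W_j$ have the increments of $W$ on $Q_j^R$, and those of a new independent Brownian motion elsewhere. The $W_j$ are independent Brownian motions. Let $Z_j$ be the corresponding solutions of (\ref{canon}), and apply Lemma \ref{lem:stability} with $\e=0$ on the event that $W$ and $W_j$ satisfy (\ref{omega}) for $Q_j$.\eop

\noindent{\bf Proof of Theorem \ref{th:tails}.} We fix the sign and drop it from $I$, $q$, $M$ and $z_u$. In Lemma \ref{lem:local} we take $Q=[0,L]$ and
\begin{equation}
\label{scales}
\ell=\sqrt u\,\log u,\qquad R=\sqrt u\,\log^3u.
\end{equation}
Then $\Delta=o(u^{-j})$ and $p=o(e^{-jI(u)})$ for every $j$. We call an event negligible if its probability is $o(e^{-jI(u)})$ for every $j$.

{\it The lower bound.} Put $u'=u+u^{-1/10}$ and
$$
r(t)=-\int_0^t\left\{W(s)-\int_0^sz_{u'}(x)\,dx\right\}ds.
$$
Khoshnevisan and Shi (1998) proved that $\e^{2/3}\log\P\{\sup_{0\le t\le1}|\int_0^tW\,ds|\le\e\}$ has a finite negative limit as $\e\downarrow0$. By the Cameron--Martin formula and Jensen's inequality, shifting a symmetric set by $\int_0^\cdot z_{u'}$ multiplies its probability by at least $e^{-I(u')}$. With Brownian scaling and the independence of the two sides of $W$, this gives
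$$
\P\left\{\sup_{[-R,R]}|r|\le u^{-4/3}\right\}\ge\exp\left\{-I(u')-CRu^{8/9}\right\}\ge\exp\left\{-I(u)-Cu^{7/5}\right\},
$$
because $\frac12+\frac89<\frac75$. The pair $(z_{u'},0)$ is $\ell$-regular with curvature $1$, and $(G-r)''=Z-z_{u'}$. So on the event just considered, apart from a negligible event, Lemma \ref{lem:stability} yields
$$
|Z(0)-z_{u'}(0)|\le C\ell^{2/3}u^{-4/9}+o(u^{-1})=o(u^{-1/10}).
$$
Then $\pm Z(0)>u$, and the lower bound in (i) follows.

{\it A variational inequality.} We claim that
\begin{equation}
\label{varineq}
z''\ge-1\mbox{ and }\pm z(0)\ge u\quad\mbox{imply}\quad\int z_u(z-z_u)\,dt\ge0.
\end{equation}
Put $y=z-z_u$. For the plus sign, $y$ is convex on the support of the symmetric nonnegative function $z_u$, and $y(0)\ge0$. So (\ref{varineq}) follows from Jensen's inequality. For the minus sign, $y$ is convex on $[0,2\sqrt u]$ and $y(0)\le0$. If $l$ is the linear function which agrees with $y$ at $0$ and $\sqrt u$, then $(y-l)z_u\ge0$ on this interval. Since $\int_0^{2\sqrt u}tz_u(t)\,dt=0$, we get
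$$
\int_0^{2\sqrt u}z_uy\,dt\ge\int_0^{2\sqrt u}z_ul\,dt=y(0)\int_0^{2\sqrt u}z_u\,dt\ge0.
$$
The negative half-line is treated in the same way.

{\it Reduction to a finite dimensional family.} Suppose that the event of Lemma \ref{lem:local}(i) occurs and that $\pm Z(s)>u$ for some $s\in[0,L]$. Put $z=z_u(\cdot-s)$. This function has at most three points of non-differentiability. Define $\phi=Z$ on the gaps which contain one of these points, and $\phi=z$ elsewhere. Then, almost everywhere,
\begin{equation}
\label{family}
\phi(t)=\sum_{j=1}^5\left(\alpha_j+\beta_jt-\tfrac12t^2\right)1_{(t_{j-1},t_j)}(t),
\end{equation}
where $t_0\le\dots\le t_5$ are knots. By (\ref{apriori}) we can take $|t_j|\le u^2$ and $|\alpha_j|,|\beta_j|\le u^3$. Since $G=G'=0$ at knots, integration by parts on each piece gives $\int\phi\,dG'=-\int_{t_0}^{t_5}G\,dt\le0$. That is, $\int\phi\,dW\ge\int\phi Z\,dt$, where integrals with respect to $W$ are defined by parts. At each point $\phi$ equals $z$ or $Z$, so that
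$$
\phi Z-\tfrac12\phi^2=zZ-\tfrac12z^2+\tfrac12(\phi-z)^2.
$$
Integrating and using (\ref{varineq}), we obtain
$$
\int\phi\,dW-\tfrac12\|\phi\|^2\ge I(u)+\tfrac12\|\phi-z\|^2.
$$
For a nonrandom $\theta$ with $|\theta|\le u$, and $U$ as in (ii), define
$$
\Psi(\phi)=\int(\phi+\theta1_U)\,dW-\tfrac12\|\phi+\theta1_U\|^2.
$$
We have $\int_Uz\,dt=\pm I'(u)$ by (\ref{rates}), and $\theta\int_U(\phi-z)\,dt\le\frac12\|\phi-z\|^2+\frac12\theta^2|U|$. Hence
\begin{equation}
\label{psi}
\Psi(\phi)\ge I(u)+\theta\left\{W(U)\mp I'(u)\right\}-\theta^2|U|.
\end{equation}

{\it The upper bound and (ii).} The H\"older seminorm of order $1/3$ of $W$ on $[-u^2,u^2]$ has the law of $u^{1/3}$ times a fixed variable with a Gaussian tail. It is therefore at most $u^2$ outside a negligible event. In that case $\Psi$ is a H\"older function of order $1/3$ of the sixteen parameters in (\ref{family}), with constant at most $u^C$ on the stated range. So there is a nonrandom grid of at most $u^{C'}$ parameter values, on which the maximum of $\Psi$ is within $1$ of its supremum. For nonrandom $\phi$ we have $Ee^{\Psi(\phi)}=1$. Now apply Markov's inequality at each grid point, and use (\ref{psi}) with $\theta=y/(2|U|)$ and with $\theta=-y/(2|U|)$. For $0\le y\le u^{5/4}$ this gives
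$$
\P\left\{M(L)>u,\ |W(U)\mp I'(u)|\ge y\right\}\le u^C\exp\left\{-I(u)-\frac{y^2}{4|U|}\right\}+o\left(e^{-2I(u)}\right).
$$
The choice $y=0$ completes the proof of (i). For $y=u^{5/4}$ we have $y^2/|U|\ge cu^{3/2}$, which dominates $u^{7/5}$. So (ii) follows from the lower bound in (i).

{\it Proof of (iii).} Take $U=[-R,L+R]$ and $\eta=\pm\{x_u/I'(u)+\Delta\}$. Consider the event that $M(L)>u$, that $|W(U)\mp I'(u)|<u^{5/4}$, and that the bound of Lemma \ref{lem:local}(ii) holds. By (i) and (ii) it has probability $(1-o(1))q(u,L)$. On this event $\sup_{[0,L]}\pm Z^\eta>u+x_u/I'(u)$, and $\eta W(U)+\frac12\eta^2|U|=x+o(1)$ uniformly. Thus (\ref{CM}) gives
$$
\liminf\frac{q(u+x_u/I'(u),L)}{q(u,L)}\ge e^{-x}.
$$
Apply this inequality again, starting from the level $\bar u=u+x_u/I'(u)$, with $-x_uI'(\bar u)/I'(u)\to-x$ in place of $x_u$. It gives $\liminf q(u,L)/q(\bar u,L)\ge e^x$, which is the reverse bound.\eop

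The following coupling lemma covers all three estimators.

\begin{lemma}
\label{lem:coupling}
Let $[a,b]$ lie in the interior of a compact interval $J$. Let $\kappa=V''$, $w$ and $\sigma$ be functions on $J$ with values in $[1/A,A]$, H\"older continuous of order $\beta\le1$ with constant $A$. Put
$$
h=\left(\frac{\sigma^2}{nw^2\kappa^2}\right)^{1/5},\qquad t(x)=\int_a^x\frac{dy}{h(y)}\,.
$$
There are $\e_0,\delta,C>0$, depending only on $a,b,J,\beta,A$, for which the following holds. Let $B$ be a Brownian motion. Suppose that on an event $E_n$ we have a convex piecewise linear function $\hat V$ and a function $G_n\ge0$ on $J$ such that $v=\hat V-V$ satisfies $|v|\le\e_0$, $G_n$ vanishes at the kinks of $\hat V$, and $G_n$ is the integral of a right-continuous function $G_n'$ of bounded variation with
\begin{equation}
\label{equation}
\begin{split}
&\left|G_n'(y)-G_n'(x)-\int_x^ywv\,ds+n^{-1/2}\int_x^y\sigma\,dB\right|\\
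&\qquad\qquad\le A\left\{\int_x^yv^2\,ds+\frac{(y-x)\log n}{\sqrt n}+\frac{\log n}n\right\}
\end{split}
\end{equation}
for all $x<y$ in $J$. Then there is a version of $Z$ such that on $E_n$, apart from an event of probability at most $C/n$,
$$
\sup_{x\in[a,b]}\left|\frac{v(x)}{\kappa(x)h(x)^2}-Z(t(x))\right|\le Cn^{-\delta},\qquad\sup_{[a,b]}|v|\le Cn^{-2/5}\log^2n.
$$
\end{lemma}

\noindent{\bf Proof.} We may take $n$ large. Put $\omega(d)=(\sqrt{d/n}+1/n)\log n$. Outside an event of probability $C/n$, the stochastic term in (\ref{equation}) is at most $C\omega(y-x)$ in absolute value for all $x<y$. The same bound holds for the last two terms on the right. By (\ref{equation}) the jumps of $G_n'$ are at most $A\log n/n$. At a kink $G_n$ has a minimum, so both one-sided derivatives there are bounded by $A\log n/n$.

{\it Distances between kinks.} Let $\hat V$ be linear on an interval of length $d$, and let $m$ be the maximum of $|v|$ there. Since $v''=-\kappa$, a second difference gives $m\ge d^2/(16A)$. Therefore $|v'|\le2m/d+Ad\le Cm/d$, and so $\int wv^2\ge cm^2d$.

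Fix a compact interval $J_0$ in the interior of $J$ which has $[a,b]$ in its interior. If $\e_0$ is small, the bound $m\ge d^2/(16A)$ shows that there are kinks in $J$ on both sides of $J_0$. On the open interval between two successive kinks, integration by parts gives
$$
\int v\,dG_n'\le\frac{Cm\log n}n-\int\kappa G_n\,dx\le\frac{Cm\log n}n\,.
$$
On this interval $G_n'-\int^\cdot wv$ has oscillation at most $C\{m^2d+\omega(d)\}$, and the concave function $v$ has total variation at most $4m$. Hence
$$
cm^2d\le\int wv^2\,dx\le Cm\left\{m^2d+\omega(d)\right\}.
$$
For small $\e_0$ this implies $d^3\le Cmd\le C\omega(d)$, so that $d\le Cn^{-1/5}(\log n)^{2/5}$.

Next take any two kinks in $J_0$ at a distance $d\asymp n^{-1/5}\log n$. Between them, (\ref{equation}) gives $|\int wv|\le A\e_0\int|v|+C\omega(d)$. So, again for small $\e_0$, either $v$ has a zero between them or $\int|v|\le C\omega(d)$. In both cases there is a point between them where $|v|\le Cn^{-2/5}(\log n)^{1/2}$.

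{\it Local comparison.} Define $W(t(x))=\int_a^xh^{-1/2}\,dB$ for $x\in J$, and extend $W$ independently to a standard two-sided Brownian motion. Let $(Z,G)$ solve (\ref{canon}), and put $\ell=\log n$ and $R=\log^3n$. By Lemma \ref{lem:local}(i) we may assume that $(Z,G)$ is $\ell$-regular on $[-2R,t(b)+2R]$.

Take a grid of $O(n^{1/5})$ points in $[a,b]$ with mesh at most $\min h$. For a grid point $x_0$, denote values at $x_0$ by a subscript $0$, write $x=x_0+h_0s$, and set
$$
z(s)=\frac{v(x)}{\kappa_0h_0^2}\,,\qquad g(s)=\frac{G_n(x)}{w_0\kappa_0h_0^4}\,.
$$
By the first part of the proof, $(z,g)$ is $\ell$-regular on $[-2R,2R]$, with curvature $\kappa(x)/\kappa_0$. So (\ref{apriori}) holds for $|s|\le R+1$, which proves the bound on $|v|$.

For these $s$, the functions $\kappa,w,\sigma,h$ differ from their values at $x_0$ by factors $1+O(Rn^{-\beta/5})$. Divide (\ref{equation}) by $w_0\kappa_0h_0^3=\sigma_0(h_0/n)^{1/2}$. This gives
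$$
g'(s)-g'(0)=\int_0^sz\,ds'-\int_{x_0}^x\frac\sigma{\sigma_0\sqrt{h_0}}\,dB+O(n^{-\beta/11}).
$$
The stochastic integral differs from $W(t(x))-W(t_0)$ by a Wiener integral of variance $O(R^3n^{-2\beta/5})$. Also $t(x)-t_0-s=O(R^2n^{-\beta/5})$. By the reflection principle and the modulus of continuity of $W$, the stochastic integral is therefore $W(t_0+s)-W(t_0)+O(n^{-\beta/11})$, for all grid points and all $|s|\le R+1$, outside an event of probability $C/n$. Comparing with (\ref{canon}), we find
$$
\bigl(g-G(t_0+\cdot)-r\bigr)''=z-Z(t_0+\cdot),\qquad|r|\le CRn^{-\beta/11},
$$
where $r$ is the integral of the remainder terms. Lemma \ref{lem:stability}, centered at each $s\in[-1,1]$, gives $|z(s)-Z(t_0+s)|\le Cn^{-\beta/34}$. By (\ref{apriori}), replacing $t_0+s$ by $t(x)$ and $\kappa_0h_0^2$ by $\kappa(x)h(x)^2$ causes smaller errors.\eop

\noindent{\bf Proof of Theorem \ref{th:coupling}.} Choose a compact interval $J'$ in the interior of $J$ which has $[a,b]$ in its interior. We apply Lemma \ref{lem:coupling} on $J'$, with a larger constant $A$, with $w=\sigma^2=f$, and with $G_n$ as in (\ref{char}).

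Koml\'os, Major and Tusn\'ady (1975) construct a Brownian bridge $B^\circ$ such that $\sup|\F_n-F+n^{-1/2}B^\circ(F)|\le C\log n/n$ with probability at least $1-C/n$. Write $B^\circ(s)=B_0(s)-sB_0(1)$ for a Brownian motion $B_0$, and define $B$ by $dB_0(F)=\sqrt f\,dB$. We may assume $|B_0(1)|\le\log n$. Since $f-\hat f_n=f(1-e^{-v})=fv+O(v^2)$, we get (\ref{equation}) whenever $|v|\le1$ on $J'$.

Kim and Samworth (2016) proved that $E\int(\hat f_n^{1/2}-f^{1/2})^2\,dx\le Cn^{-4/5}$, uniformly over all log-concave densities on $\R$. Moreover, for each $\e_0>0$ there is an $\e_1>0$ such that, for $f\in{\cal F}$ and log-concave $g$,
$$
\int\left(g^{1/2}-f^{1/2}\right)^2dx\le\e_1\quad\mbox{implies}\quad\sup_{J'}|\log g-\log f|\le\e_0.
$$
Otherwise there would be counterexamples $(f_j,g_j)$ with $\e_1\to0$. Along a subsequence, $\log f_j$ converges uniformly on $J$ by the Arzel\`a--Ascoli theorem, and $\log g_j$ converges almost everywhere on $J$ to the same finite limit. By concavity the latter convergence is uniform on $J'$, a contradiction. So, by Markov's inequality, $|v|\le\e_0$ on $J'$ with probability at least $1-Cn^{-4/5}$.

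Finally, $1/h=n^{1/5}\nu$ and $f\kappa h^2=n^{-2/5}\lambda$. Hence $D_n=(1+O(|v|))\,v/(\kappa h^2)$, and the theorem follows from Lemma \ref{lem:coupling}.\eop

\noindent{\bf Proof of Theorem \ref{th:gumbel}.} Put $T=n^{1/5}$. By Theorem \ref{th:coupling} it suffices to prove the result for $M^\pm(\tau T)$ in place of $M_n^\pm$. We use the classical method of long and short blocks, with lengths $L=(\log T)^{2/5}$ and $S=(\log T)^{3/10}$. Define
$$
v_\pm=\inf\{v:q_\pm(v,L)\le L/T\}.
$$
Let $\bar v_\pm$ solve $I_\pm(\bar v_\pm)=\log T$. These numbers are the leading terms in (\ref{centering}), and $\bar v_\pm\asymp L$. Apply Theorem \ref{th:tails}(i) at the two levels at distance $C\bar v_\pm^{-1/10}$ from $\bar v_\pm$, with $C$ large. This shows that
\begin{equation}
\label{vpm}
v_\pm=\bar v_\pm+O\left((\log T)^{-1/25}\right),\qquad v_\pm I_\pm'(v_\pm)\sim\tfrac52\log T=\tfrac12\log n.
\end{equation}
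By the definition of $v_\pm$ and Theorem \ref{th:tails}(iii), $q_\pm(v_\pm,L)\sim L/T$. So, for all levels of the form $y_\pm=v_\pm+(x_\pm+o(1))/I_\pm'(v_\pm)$,
\begin{equation}
\label{oneblock}
q_\pm(y_\pm,L)\sim e^{-x_\pm}L/T.
\end{equation}
Take $U=[-L,2L]$ in Theorem \ref{th:tails}(ii). With conditional probability tending to one, $W(U)$ is positive given $M^+(L)>y_+$, and negative given $M^-(L)>y_-$. Hence
\begin{equation}
\label{both}
\P\{M^+(L)>y_+,\ M^-(L)>y_-\}=o(L/T).
\end{equation}

We use Lemma \ref{lem:local}(iii) with the scales (\ref{scales}) for $u=v_-$. Then $R=o(S)$, $\Delta I_\pm'(v_\pm)\to0$ and $p=o(T^{-2})$. An interval of length $L$ contains $j=\lfloor L/(2S)\rfloor$ intervals of length $S$ at mutual distances at least $S$, and therefore
$$
1-\{1-q_\pm(y_\pm,S)\}^j\le q_\pm(y_\pm-\Delta,L)+jp=O(L/T).
$$
Since $j\to\infty$, this implies $q_\pm(y_\pm,S)=o(L/T)$.

Now divide $[0,\tau T]$ into alternating intervals of lengths $L$ and $S$. There are $m\sim\tau T/L$ of each kind. The probability that a level is exceeded on a short interval, or on the incomplete last interval, tends to zero. On the long intervals we replace $Z$ by independent copies. Outside an event of probability $mp\to0$ this changes the suprema by at most $\Delta$, and such a change of the levels does not affect (\ref{oneblock}) and (\ref{both}). Thus
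\begin{align*}
\P\{M^+(\tau T)\le y_+,\ M^-(\tau T)\le y_-\}
&=\left\{1-\left(e^{-x_+}+e^{-x_-}+o(1)\right)\frac LT\right\}^m+o(1)\\
&\longrightarrow\exp\left\{-\tau\left(e^{-x_+}+e^{-x_-}\right)\right\}.
\end{align*}
This holds for every $\tau>0$. For $\tau=1$, the convergence of the marginal distributions shows that $I_\pm'(v_\pm)(u_n^\pm-v_\pm)\to0$. Together with (\ref{vpm}) this gives (\ref{gumbel}) and (\ref{centering}).\eop

\noindent{\bf Proof of Theorem \ref{th:other}.} It suffices to verify the conditions of Lemma \ref{lem:coupling}, with $w=1$, on events of probability tending to one. The preceding proof then applies.

In model (a) put $G_n(x)=n^{-1}\sum_i\{\hat V_n(i/n)-Y_i\}(x-i/n)_+$. Adding $\e(x-\cdot)_+$ to $\hat V_n$ preserves convexity for $\e>0$, and also for small $\e<0$ if $x$ is a kink. So $G_n\ge0$, with equality at the kinks. We have $\sup_J|v|\to0$ in probability, see Hanson and Pledger (1976) and D\"umbgen, Freitag and Jongbloed (2004). If $|v|\le1$ on $J$, its total variation there is bounded by convexity, so Riemann sums of $v$ differ from integrals by $O(1/n)$. The partial sums of the errors can be approximated by $\sigma$ times a Brownian motion with uniform error $O(\log n)$ (Koml\'os, Major and Tusn\'ady 1975, 1976). This gives (\ref{equation}).

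In model (b) let $G_n$ be the twice integrated difference of $\hat V_n(x)\,dx$ and $d\F_n$. Groeneboom, Jongbloed and Wellner (2001b, Lemma 2.2 and Theorem 3.1) show that the piecewise linear estimator satisfies $G_n\ge0$, with equality at its kinks, and is uniformly consistent away from zero. Then (\ref{equation}) follows from the Brownian bridge approximation used in the proof of Theorem \ref{th:coupling}.\eop

For the bootstrap we need to know that the law of $M^\pm(T)$ is insensitive to small changes of the level and of $T$.

\begin{lemma}
\label{lem:anti}
Let $0<\delta<1$ and $\eta=T^{-\delta}$. For all large $T$, all $T'\in[T,(1+\eta)T]$ and all $x\in\R$,
$$
\P\left\{M^\pm(T)\le x+\eta,\ M^\pm(T')>x-\eta\right\}\le C\eta\log^9T.
$$
\end{lemma}

\noindent{\bf Proof.} Write $q(x)=q_\pm(x,1)$. Take $\ell=\log T$ and $R=\log^3T$ in Lemma \ref{lem:local}, so that $\Delta$ and $p$ are smaller than any power of $1/T$.

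Suppose first that $q(x+2\eta)\ge T^{-1}\log^6T$. There are at least $T/(4R)$ unit intervals in $[0,T]$ at mutual distances at least $2R$. So Lemma \ref{lem:local}(iii) gives
$$
\P\{M^\pm(T)\le x+\eta\}\le\exp\left\{-\tfrac14\log^3T\right\}+Tp,
$$
which is enough.

Now suppose that $q(x+2\eta)<T^{-1}\log^6T$. Use (\ref{CM}) and Lemma \ref{lem:local}(ii), with drift $\pm4\eta$ on $U=[-R,R+1]$, and restrict the expectation to $|W(U)|\le R$. We get
$$
q(x+2\eta)\ge e^{-C\eta R}\left\{q(x-\eta)-T^{-3}\right\},
$$
and hence $q(x-\eta)\le(1+C\eta R)\,q(x+2\eta)+T^{-3}$. On the event in the lemma, either the supremum over one of the first $\lfloor T\rfloor$ unit intervals lies in $(x-\eta,x+\eta]$, or the supremum over one of at most $\eta T+2$ further unit intervals exceeds $x-\eta$. Its probability is therefore at most
$$
T\{q(x-\eta)-q(x+2\eta)\}+(\eta T+2)\,q(x-\eta)\le C\eta\log^9T.
$$
\eop

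\noindent{\bf Proof of Theorem \ref{th:bootstrap}.} All bounds are uniform in $f\in{\cal F}$, and $\delta>0$ may decrease from line to line. Choose compact intervals $[a,b]\subset J'\subset J''\subset J$, each in the interior of the next. By Theorem \ref{th:coupling}, applied to $J''$, we have $\sup_{J''}|\hat f_n-f|\le Cn^{-2/5}\log^2n$ on an event $E_n$ of probability $1-O(n^{-\delta})$.

Write $\tilde f_n$ as the sum of the smoothed versions of $f$ and of $\hat f_n-f$. On $J'$, the first term and its first two derivatives are within $O(b_n^\beta)$ of those of $f$, and its second derivative has a bounded H\"older constant of order $\beta$. Since $K''$ is Lipschitz, on $E_n$ the $j$th derivative of the second term is $O(b_n^{-j}n^{-2/5}\log^2n)$ for $0\le j\le3$. Choose $\beta'\in(0,\beta]$ with $(2+\beta')\gamma<2/5$. By interpolation, the second derivative of this term has a H\"older constant of order $\beta'$ which tends to zero. So on $E_n$, for large $n$ and some fixed $A'$,
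\begin{equation}
\label{pilot}
\tilde f_n\in{\cal F}(J',\beta',A'),\qquad\sup_{[a,b]}|\tilde\lambda_n/\lambda-1|+|\tilde\tau_n/\tau-1|\le Cn^{-\delta}.
\end{equation}

Let $N(T)=\max\{M^-(T),\rho M^+(T)\}$, and let $\Pi_n$ be the distribution function of $N(\tau n^{1/5})$. The band covers $f$ if and only if $\hat M_n\le c_n^*$, where
$$
\hat M_n=n^{2/5}\sup_{[a,b]}\frac{\max\{\hat f_n-f,\ \rho(f-\hat f_n)\}}{\tilde\lambda_n}\,.
$$
By Theorem \ref{th:coupling} and (\ref{pilot}), $\hat M_n$ is within $Cn^{-\delta}$ of $N(\tau n^{1/5})$, except with probability $O(n^{-\delta})$. Conditionally on data in $E_n$, the same theorem applies to the density $\tilde f_n$, and couples $M_n^*$ in the same way to $N(\tilde\tau_nn^{1/5})$. We now use Lemma \ref{lem:anti} for both signs. It shows that, for some nonrandom $\e_n=O(n^{-\delta})$, the jumps of $\Pi_n$ are at most $\e_n$ and
$$
\sup_x\left|\P\{\hat M_n\le x\}-\Pi_n(x)\right|\le\e_n,\qquad
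\sup_x\left|\P\{M_n^*\le x\mid X_1,\dots,X_n\}-\Pi_n(x)\right|\le\e_n,
$$
the latter on $E_n$. On $E_n$ the quantile $c_n^*$ therefore lies between the nonrandom numbers $\Pi_n^{-1}(1-\alpha-\e_n)$ and $\Pi_n^{-1}(1-\alpha+\e_n)$. Hence
$$
\left|\P\{\hat M_n\le c_n^*\}-(1-\alpha)\right|\le3\e_n+\P(E_n^c)=O(n^{-\delta}).
$$
By the proof of Theorem \ref{th:gumbel}, both of these numbers are asymptotically equivalent to $\max\{1,2^{-3/5}\rho\}(\frac34\log n)^{2/5}$. This gives the last assertion.\eop

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Agmon, S. (1982). {\it Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}. Princeton University Press.
\item Azadbakhsh, M., Jankowski, H. and Gao, X. (2014). Computing confidence intervals for log-concave densities. {\it Comput.\ Statist.\ Data Anal.} 75, 248--264.
\item Balabdaoui, F., Rufibach, K. and Wellner, J. A. (2009). Limit distribution theory for maximum likelihood estimation of a log-concave density. {\it Ann.\ Statist.} 37, 1299--1331.
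\item Bickel, P. J. and Rosenblatt, M. (1973). On some global measures of the deviations of density function estimates. {\it Ann.\ Statist.} 1, 1071--1095.
\item Chen, Y. and Samworth, R. J. (2013). Smoothed log-concave maximum likelihood estimation with applications. {\it Statist.\ Sinica} 23, 1373--1398.
\item Chernozhukov, V., Chetverikov, D. and Kato, K. (2014). Anti-concentration and honest, adaptive confidence bands. {\it Ann.\ Statist.} 42, 1787--1818.
\item Deng, H., Han, Q. and Sen, B. (2023). Inference for local parameters in convexity constrained models. {\it J. Amer.\ Statist.\ Assoc.} 118, 2721--2735.
\item D\"umbgen, L. (2003). Optimal confidence bands for shape-restricted curves. {\it Bernoulli} 9, 423--449.
\item D\"umbgen, L., Freitag, S. and Jongbloed, G. (2004). Consistency of concave regression with an application to current-status data. {\it Math.\ Methods Statist.} 13, 69--81.
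\item D\"umbgen, L. and Rufibach, K. (2009). Maximum likelihood estimation of a log-concave density and its distribution function: basic properties and uniform consistency. {\it Bernoulli} 15, 40--68.
\item Durot, C., Kulikov, V. N. and Lopuha\"a, H. P. (2012). The limit distribution of the $L_\infty$-error of Grenander-type estimators. {\it Ann.\ Statist.} 40, 1578--1608.
\item Groeneboom, P. (2012). Likelihood ratio type two-sample tests for current status data. {\it Scand.\ J. Statist.} 39, 645--662. arXiv:1102.4003.
\item Groeneboom, P., Jongbloed, G. and Wellner, J. A. (2001a). A canonical process for estimation of convex functions: the ``invelope'' of integrated Brownian motion $+t^4$. {\it Ann.\ Statist.} 29, 1620--1652.
\item Groeneboom, P., Jongbloed, G. and Wellner, J. A. (2001b). Estimation of a convex function: characterizations and asymptotic theory. {\it Ann.\ Statist.} 29, 1653--1698.
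\item Hall, P. (1991). On convergence rates of suprema. {\it Probab.\ Theory Related Fields} 89, 447--455.
\item Hanson, D. L. and Pledger, G. (1976). Consistency in concave regression. {\it Ann.\ Statist.} 4, 1038--1050.
\item Khoshnevisan, D. and Shi, Z. (1998). Chung's law for integrated Brownian motion. {\it Trans.\ Amer.\ Math.\ Soc.} 350, 4253--4264.
\item Kim, A. K. H. and Samworth, R. J. (2016). Global rates of convergence in log-concave density estimation. {\it Ann.\ Statist.} 44, 2756--2779.
\item Koml\'os, J., Major, P. and Tusn\'ady, G. (1975, 1976). An approximation of partial sums of independent RV's, and the sample DF, I and II. {\it Z. Wahrsch.\ Verw.\ Gebiete} 32, 111--131, and 34, 33--58.
\item Kosorok, M. R. (2008). Bootstrapping the Grenander estimator. {\it IMS Collections} 1, 282--292.
\item Sen, B., Banerjee, M. and Woodroofe, M. (2010). Inconsistency of bootstrap: the Grenander estimator. {\it Ann.\ Statist.} 38, 1953--1977.
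\item Walther, G., Ali, A., Shen, X. and Boyd, S. (2022). Confidence bands for a log-concave density. {\it J. Comput.\ Graph.\ Statist.} 31, 1426--1438.
\end{list}

\end{document}
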